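\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumerate}

\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Gt}{\widetilde{G}}
\renewcommand{\setminus}{\smallsetminus}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\calA{\mathcal{A}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\title{Universal words for the group of homeomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $w$ be an element of a free group. Adeleke and Holland proved that if $w\neq 1$, then every increasing
homeomorphism of the line is a value of $w$. We solve the corresponding problem for the circle:
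every orientation-preserving homeomorphism of the circle is a value of $w$ if and only if $w$ is not a proper power.
More precisely, in the universal covering group, a word that is not a proper power takes all the values
that the commutator word takes. This extends the theorem of Eisenbud, Hirsch and Neumann on single commutators,
and no larger set of values is common to all such words.
\end{abstract}

\section{Introduction}

In what follows, $F$ is the free group on a finite alphabet $\calA$, and its elements are called words.
Given a group $\Gamma$, a homomorphism $\rho : F \to \Gamma$ is a \textbf{substitution}, and $\rho(w)$ is then a
\textbf{value} of the word $w$. We call $w$ \textbf{universal} for $\Gamma$ when every element of $\Gamma$ is a value of $w$.
A \textbf{proper power} is a word of the form $v^m$ with $m \geq 2$; the trivial word is one of them.

We write $G$ for the group of orientation-preserving homeomorphisms of the circle $\R/\Z$, and $\Gt$ for its universal
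covering group, which consists of the increasing homeomorphisms of $\R$ that commute with $x \mapsto x+1$.
Maps act on the right: $xf$ is the image of $x$ under $f$, and words are read from left to right.

Ore \cite{Ore} showed that the commutator word is universal for the infinite symmetric groups.
The problem of finding all the universal words for these groups (see Silberger \cite{Silberger}) was solved by
Lyndon \cite{Lyndon} and by Dougherty and Mycielski \cite{DM}: they are the words that are not proper powers.
For the line, the answer is even simpler.

\begin{theo}[Adeleke and Holland \cite{AH}]\label{theoline}
Every non-trivial word is universal for the group of increasing homeomorphisms of $\R$.
\end{theo}

For the circle, the closest results that we know of are of two kinds.
\begin{itemize}
\item Following work of Wood \cite{Wood}, Eisenbud, Hirsch and Neumann \cite{EHN} described the products of a given number
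of commutators in $\Gt$. In particular, $g \in \Gt$ is a commutator if and only if $|xg-x|<1$ for some $x \in \R$.
Hence the commutator word is universal for $G$.
\item For general words, it is the rotation numbers of the values that have been studied, notably by
Calegari and Walker \cite{CW}. It follows from a theorem of Heuer \cite{Heuer} that every non-trivial $w \in [F,F]$ has a value
in $\Gt$ with translation number at least $1$. By continuity, $w$ then has values in $G$ with every rotation number.
\end{itemize}
The rotation number does not determine the conjugacy class, so results of the second kind do not give universality.
There is a real difference with the line here. An increasing homeomorphism $f$ of the line is determined up to conjugacy by the sign pattern
of $xf-x$, and it suffices to produce inequalities. On the circle, to obtain a rotation of finite order, or a Denjoy homeomorphism
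with a given system of gaps, one needs exact control of $\rho(w)$ along the whole circle.

In this article we obtain such control for every word that is not a proper power, and we thereby determine the universal words for $G$.

\section{The results, and the method}

\subsection{Statement of the results}

\begin{theo}\label{theocircle}
A word is universal for $G$ if and only if it is not a proper power.
\end{theo}

This will be deduced from a finer statement on the covering group.

\begin{theo}\label{theocover}
Let $w$ be a word that is not a proper power. Let $g \in \Gt$ be such that $|xg-x|<1$ for some $x \in \R$.
Then $g$ is a value of $w$ in $\Gt$.
\end{theo}

By \cite{EHN}, the assumption on $g$ cannot be weakened: among the words that are not proper powers, the commutator
has the smallest set of values in $\Gt$. Some words have more values, and we do not determine the set of values in $\Gt$
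of an arbitrary word. In $G$, on the other hand, all the sets of values are obtained.

\begin{cor}\label{corimage}
Let $w$ be a non-trivial word, written $w=v^m$ where $m \geq 1$ and $v$ is not a proper power.
The values of $w$ in $G$ are exactly the $m$-th powers. Moreover, every element of $G$ is a product of two values of $w$.
\end{cor}

The next result applies for instance to the Engel words and to the words that define the derived series.

\begin{cor}\label{corcomm}
Let $u,v$ be non-commuting words. An element $g$ of $\Gt$ is a value of $[u,v]$ if and only if $|xg-x|<1$ for some $x \in \R$.
\end{cor}

Finally, we can allow the orientation to be reversed.

\begin{cor}\label{corfull}
A word is universal for the group of all homeomorphisms of the circle if and only if it is not a proper power and
some letter has an odd exponent sum in it.
\end{cor}

\subsection{Conventions and first reductions}

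A \textbf{signed letter} is an element of $\calA \cup \calA^{-1}$. Unless stated otherwise, an interval is compact with non-empty interior,
and an affine map is increasing. Whenever we prescribe the action of a signed letter $c$ on an interval $J$, it is understood that
the prescription is extended to $J+\Z$ so as to commute with $x \mapsto x+1$, and that $c^{-1}$ acts on $Jc$ as the inverse map.

\begin{Rem}\label{remconj}
The set of values of $w$ in a group $\Gamma$ is invariant under the automorphisms of $\Gamma$. It does not change if $w$ is replaced with
a conjugate, or if the letters that do not occur in $w$ are removed from $\calA$.
\end{Rem}

\begin{Rem}\label{remonce}
If some letter occurs exactly once in $w$, occurrences of its inverse being counted, then $w$ is universal for every group:
send all the other letters to the identity.
\end{Rem}

\subsection{Method, and plan of the article}

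We rely on the \emph{stackings} of Louder and Wilton \cite{LW}. A stacking assigns heights to the vertices of the cycle labelled by $w$, in such
a way that each letter acts as an increasing partial map. We place a stacking and its mirror image side by side on the circle,
and we thicken their vertices into intervals. This yields a substitution for which $w$ agrees with $g$ outside of four intervals.

To correct the error, we modify the substitution on two intervals, the \emph{gates}. The difficulty is that a letter occurs many times in $w$,
so that a modification made for the sake of one occurrence disturbs the others. Cutting $w$ at its highest and lowest vertices
gives two factors that occur nowhere else, and we use this to ensure that a trajectory crosses a gate at most once at a wrong time.
The equation to be solved then becomes a self-affine one, of the kind that defines fractal interpolation functions \cite{Barnsley},
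and the contraction principle applies.

Section \ref{secnec} deals with proper powers, and derives Theorem \ref{theocircle} from Theorem \ref{theocover}.
Section \ref{secstack} contains what we need on stackings. The approximate solution is built in Section \ref{secfirst}
and corrected in Section \ref{seccorrect}, which completes the proof of Theorem \ref{theocover}.
The three corollaries are proved in Section \ref{secspecial}.

\section{Deriving Theorem \ref{theocircle} from Theorem \ref{theocover}}\label{secnec}

\begin{prop}\label{proppower}
For every $m \geq 2$, some element of $G$ is not the $m$-th power of any homeomorphism of the circle.
\end{prop}

\begin{proof}
For small $\varepsilon>0$, the map $g : x \mapsto x+\frac{1}{m}+\varepsilon \sin^2(\pi m x)$ defines an element of $G$.
Its set of periodic points is $O:=\frac{1}{m}\Z/\Z$, and it has no fixed point. Assume that $f^m=g$.
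Then $f$ has no fixed point, so it preserves the orientation. As $f$ commutes with $g$, it permutes the $m$ points of $O$,
and it preserves their cyclic order. Hence $f^m$ fixes them, which is absurd.
\end{proof}

Thus no proper power is universal for $G$. Conversely, every element of $G$ has a lift $g \in \Gt$ that maps $0$ into $[0,1)$.
If $w$ is not a proper power, Theorem \ref{theocover} shows that this lift is a value of $w$, and it remains to project onto $G$.

\section{Stackings}\label{secstack}

From now on and until the end of Section \ref{seccorrect}, we fix a word $w$ that is not a proper power.
By Remarks \ref{remconj} and \ref{remonce}, we may assume that $w=s_1 \cdots s_n$ is cyclically reduced, the $s_t$ being signed letters,
and that every letter of $\calA$ occurs at least twice in it.

\subsection{The theorem of Louder and Wilton}

Consider the cycle with vertex set $\Z/n\Z$ in which the edge number $t$ joins $t-1$ to $t$.
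Crossing this edge from $t-1$ to $t$ is called an \textbf{$s_t$-step}, and crossing it from $t$ to $t-1$ is called an \textbf{$s_t^{-1}$-step}.
Since $w$ is cyclically reduced, two distinct $c$-steps have distinct origins and distinct ends.

\begin{lemma}[{\cite[Section 3]{LW}}]\label{lemstack}
There is an injective map $h : \Z/n\Z \to \R$ such that, for every signed letter $c$ and any two $c$-steps $i \to j$ and $i' \to j'$,
$$h(i)<h(i') \iff h(j)<h(j').$$
\end{lemma}

Indeed, it is proved in \cite{LW} that an immersed loop in a finite graph $Y$ that is not a proper power lifts to an embedded loop in $Y \times \R$.
One takes for $Y$ the bouquet of circles indexed by $\calA$, and for $h(t)$ the real coordinate of the vertex $t$.

\subsection{Two factors that occur only once}

After a cyclic permutation of $w$, we may assume that $h$ attains its maximum at $0$. Let $k \in \{1,\dots,n-1\}$ be the vertex where it attains its minimum. Set
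$$p:=s_1 \cdots s_k \quad \text{and} \quad q:=s_{k+1} \cdots s_n.$$
The following observation goes back to Duncan and Howie \cite{DH}.

\begin{lemma}\label{lemunique}
A sequence of consecutive steps that spells $p$ must start from $0$. One that spells $q$ must start from $k$.
\end{lemma}

\begin{proof}
Suppose that $p$ is spelt from a vertex $i \neq 0$ to a vertex $j$. We have $h(i)<h(0)$, and applying Lemma \ref{lemstack} to each letter of $p$
gives $h(j)<h(k)$, which is impossible. Likewise, if $q$ is spelt from $i \neq k$ to $j$, then $h(i)>h(k)$ gives $h(j)>h(0)$.
\end{proof}

If $p$ or $q$ had length $1$, some letter would thus occur only once in $w$. Therefore
$$2 \leq k \leq n-2.$$
We introduce two reduced words of length $n-2$:
$$u_1:=s_{k+2} \cdots s_n\, s_1 \cdots s_{k-1} \quad \text{and} \quad u_2:=s_2 \cdots s_{n-1}.$$

\begin{cor}\label{corunique}
None of the words $p,p^{-1},q,q^{-1}$ is a factor of $u_1$ or of $u_2$.
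\end{cor}

\begin{proof}
By Lemma \ref{lemunique}, an occurrence of $p^{\pm 1}$ on the cycle uses the edges $1$ and $k$, and an occurrence of $q^{\pm 1}$ uses
the edges $k+1$ and $n$. However, $u_1$ avoids the edges $k$ and $k+1$, and $u_2$ avoids the edges $1$ and $n$.
\end{proof}

\section{An approximate solution}\label{secfirst}

Let $g$ be as in Theorem \ref{theocover}. The identity is a value of $w$, so we assume that $g \neq \id$. By continuity, $0<|xg-x|<1$ for some $x$.
Conjugation by $x \mapsto -x$ is an automorphism of $\Gt$, so by Remark \ref{remconj} we may assume that
$$0<xg-x<1 \quad \text{for some } x \in \R.$$

\subsection{Cutting the circle}

\begin{lemma}\label{lemnormal}
After replacing $g$ with a conjugate in $\Gt$, we can find an interval $U=[x_0,x_3]$ such that:
\begin{enumerate}[(i)]
\item $x_3<x_0g$ and $x_3g<x_0+1$;
\item $g^2$ is affine on $U$;
\item either $xg^2=x+1$ for all $x \in U$, or $Ug^2$ is disjoint from $U \cup Ug$ modulo $1$.
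\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Omega:=\{x : 0<xg-x<1\}$ is open, non-empty and invariant under $g$. Any small enough interval around a point of $\Omega$ satisfies (i).
If $xg^2=x+1$ throughout $\Omega$, there is nothing more to do.

Otherwise, take $x \in \Omega$ with $xg^2 \neq x+1$. The points $x,xg,xg^2$ are distinct modulo $1$. Hence, for a small interval $U$ around $x$,
the intervals $U,Ug,Ug^2$ are pairwise disjoint modulo $1$. Choose $\varphi \in \Gt$ that is the identity outside of $Ug^2+\Z$ and
such that $g^2\varphi$ is affine on $U$. Then $\varphi^{-1}g\varphi$ has the required properties.
\end{proof}

Choose points $x_1,x_2$ with $x_0<x_1<x_2<x_3$, and set $y_i:=x_ig$. We cut $[x_0,x_0+1]$ into six consecutive intervals:
\begin{gather*}
S_0:=[x_0,x_1], \qquad S_1:=[x_1,x_2], \qquad S_2:=[x_2,x_3], \\
S_3:=[x_3,y_2], \qquad S_4:=[y_2,y_3], \qquad S_5:=[y_3,x_0+1].
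\end{gather*}
Note that
$$S_0g=[y_0,y_1] \subset S_3, \qquad S_1g=[y_1,y_2], \qquad S_2g=S_4, \qquad (S_3 \cup S_4 \cup S_5)g=[y_3,y_0+1].$$
As $S_4g=S_2g^2$, property (iii) has the following consequence:
\begin{equation}\label{eqposition}
\text{modulo $1$, the interval $S_4g$ is disjoint from $S_0$ and lies in $S_2$, in $S_3$ or in $S_5$.}
\end{equation}

\subsection{Cells and rules}

We attach intervals, called \textbf{cells}, to the vertices of the cycle. The cell of the vertex $0$ is
$$B:=[y_3-1,y_2],$$
which covers, modulo $1$, the complement of the interior of $S_4$. The vertex $k$ has one cell $M$, and every other vertex $t$ has two cells $L_t$ and $R_t$.
We choose all of these pairwise disjoint and inside the interior of $S_4$, as follows: the $L_t$ lie on the left of $M$, the $R_t$ lie on its right, and
on either side the distance to $M$ increases with $h(t)$.

Let $W_t$ be the interval that lies between $L_t$ and $R_t$, and let $W'_t$ be the one that lies between $R_t-1$ and $L_t$.
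Thus $M \subset W_t$ and $B \subset W'_t$. We cut $M$ into five consecutive intervals $M_1,\dots,M_5$.

To each edge $t$ of the cycle we now attach a \textbf{rule}, which prescribes $s_t$ on some intervals.
\begin{itemize}
\item For $t \notin \{1,k,k+1,n\}$, the letter $s_t$ maps $L_{t-1}$ and $R_{t-1}$ affinely onto $L_t$ and $R_t$, respectively.
\item The letter $s_1$ maps $S_5-1$, $\;S_0$ and $S_1 \cup S_2 \cup S_3$ affinely onto $R_1-1$, $\;W'_1$ and $L_1$, respectively.
\item The letter $s_n$ maps $R_{n-1}-1$, $\;W'_{n-1}$ and $L_{n-1}$ affinely onto $[y_3-1,y_0]$, $\;S_0g$ and $S_1g$, respectively.
\item The letter $s_{k+1}$ maps $M_1$, $\;M_2$ and $M_3 \cup M_4 \cup M_5$ affinely onto $L_{k+1}$, $\;W_{k+1}$ and $R_{k+1}$, respectively.
\end{itemize}
Under these rules, $q$ maps $M_1$ affinely onto $S_1g$, and $M_3 \cup M_4 \cup M_5$ affinely onto $[y_3,y_0+1]$.
We choose the two inner cut points of $M_3 \cup M_4 \cup M_5$ so that $M_iq=S_ig$ for $i=3,4,5$.
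Besides, the word $p':=s_1 \cdots s_{k-1}$ maps $S_1 \cup S_2 \cup S_3$ affinely onto $L_{k-1}$, and $S_5$ affinely onto $R_{k-1}$.
Here is the last rule.
\begin{itemize}
\item The letter $s_k$ maps $S_2p'$ and $W_{k-1}$ affinely onto $M_2$ and $M_4$, respectively. For $i \in \{1,3,5\}$, it maps $S_ip'$ onto $M_i$ by
the unique homeomorphism for which $p's_kq=g$ on $S_i$.
\end{itemize}
Each rule can also be read backwards, so every $c$-step provides a prescription for $c$.

\begin{lemma}\label{lemcoherent}
Let $c$ be a signed letter. The prescriptions provided by distinct $c$-steps have disjoint domains, and together they define an increasing map.
\end{lemma}

\begin{proof}
By Lemma \ref{lemstack}, the $c$-steps can be listed as $i_1 \to j_1,\dots,i_r \to j_r$ in such a way that both $h(i_m)$ and $h(j_m)$ increase with $m$.
If none of them involves $0$ or $k$, then $c$ maps the intervals
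$$L_{i_r}<\cdots<L_{i_1}<R_{i_1}<\cdots<R_{i_r}$$
onto the intervals
$$L_{j_r}<\cdots<L_{j_1}<R_{j_1}<\cdots<R_{j_r},$$
and the claim is clear.

A step that involves $k$ can only be the first one. In each list, the two middle terms are then replaced with a single interval, which is $M$ for the vertex $k$
and $L_t \cup W_t \cup R_t$ for a vertex $t \neq k$. This interval lies between the remaining terms of its list.

A step that involves $0$ can only be the last one. In each list, the two outer terms are then replaced with a single interval, which is $B$ for the vertex $0$
and $(R_t-1) \cup W'_t \cup L_t$ for a vertex $t \neq 0$. The remaining terms lie between this interval and its translate by $1$.

No step joins $0$ to $k$, so the two lists are in the same order in all cases.
\end{proof}

\subsection{Grafting}

We extend the rules by creating new intervals, called \textbf{buds}. A \textbf{block} is a cell or a bud, and blocks are considered modulo $1$.
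The following properties hold for the cells, and they will be maintained:
\begin{itemize}
\item the blocks are finitely many and pairwise disjoint, and all of them except $B$ lie in the interior of $S_4$;
\item each signed letter is an increasing partial map, and each component of its domain begins and ends with a block.
\end{itemize}
In particular, a block is either included in the domain of a signed letter or disjoint from it.

Let $X$ be a block that is disjoint from the domain of a signed letter $c$. It lies in a component $(\alpha,\beta)$ of the complement of this domain.
The point $\alpha c$ is the right endpoint of a block. Just to its right, we can therefore choose an interval $X' \subset (\alpha c,\beta c)$ that
lies in the interior of $S_4$ modulo $1$ and meets no block. We let $c$ map $X$ affinely onto $X'$, and we declare that $X'$ is a bud,
with \textbf{parent} $X$ and \textbf{incoming letter} $c$. The two properties above are preserved.

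The cells have depth $0$, and the depth of a bud exceeds that of its parent by $1$. For $d=0,\dots,n-1$ in turn, we perform this operation for each block $X$
of depth $d$ and each signed letter that is not yet defined on $X$. Then we extend every letter to an element of $\Gt$. This gives a substitution
$$\rho : F \longrightarrow \Gt,$$
and \emph{unless stated otherwise, words act through $\rho$}.

Given a block $X$ of depth less than $n$ and a signed letter $c$, exactly one of the following situations occurs.
\begin{enumerate}[(a)]
\item $X$ is a cell of a vertex $t$, and $c \in \{s_{t+1},s_t^{-1}\}$ acts on it by the corresponding rule.
\item $c$ acts on $X$ as a restriction of one of the four affine maps
$$W_{k-1} \xrightarrow{\;s_k\;} M_4, \qquad W_{k+1} \xrightarrow{\;s_{k+1}^{-1}\;} M_2, \qquad
W'_{n-1} \xrightarrow{\;s_n\;} S_0g, \qquad W'_1 \xrightarrow{\;s_1^{-1}\;} S_0.$$
\item $c$ maps $X$ affinely onto a bud with parent $X$ and incoming letter $c$.
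\item $X$ is a bud with incoming letter $c^{-1}$.
\end{enumerate}

\subsection{The escape lemma}

Define four intervals by
$$D_1:=M_4\,s_{k+1} \cdots s_{n-1} \subset R_{n-1}, \qquad D'_1:=D_1s_n=S_4g,$$
$$D_2:=(S_0g)\,p' \subset L_{k-1}, \qquad D'_2:=D_2s_k \subset M_3.$$
Modulo $1$, they lie in four distinct cells, since $D'_1$ lies in $B$ by \eqref{eqposition}.

\begin{Def}
The \textbf{gates} are the pairs $(D_1,s_n)$, $(D'_1,s_n^{-1})$, $(D_2,s_k)$ and $(D'_2,s_k^{-1})$, together with those obtained by integer
translations of the intervals. Given a set $J \subset \R$ and a signed letter $c$, we say that $(J,c)$ \textbf{meets a gate} when there is a gate $(D,c)$
such that $J$ meets the interior of $D$.
\end{Def}

The pair $(J,c)$ meets a gate if and only if $(Jc,c^{-1})$ does. Moreover, by Lemma \ref{lemcoherent}, the rule of an edge other than $k$ and $n$ never involves a gate,
and neither do situations (b), (c) and (d).

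\begin{lemma}[Escape lemma]\label{lemescape}
Let $c_0c_1 \cdots c_m$ be a reduced word, with $m<n$, that has none of $p,p^{-1},q,q^{-1}$ as a factor. Let $(D,c_0)$ be a gate, and set
$J_i:=Dc_0 \cdots c_i$. Then:
\begin{enumerate}[(i)]
\item for $0 \leq i \leq m$, the interval $J_i$ lies in a block;
\item for $0 \leq i<m$, the letter $c_{i+1}$ is affine on $J_i$, and $(J_i,c_{i+1})$ does not meet a gate.
\end{enumerate}
\end{lemma}

\begin{proof}
All inclusions are meant modulo $1$. We show by induction that $J_i$ is in one of the following states, and we check (ii) along the way.
\begin{enumerate}[(I)]
\item $J_i$ lies in a bud of depth at most $i$ with incoming letter $c_i$.
\item $J_i$ lies in $L_t$ or $R_t$ for some $t$, and $c_0 \cdots c_i$ ends with
$$s_1 \cdots s_t \quad \text{or} \quad s_k^{-1} \cdots s_{t+1}^{-1} \qquad \text{if } 0<t<k,$$
$$s_{k+1} \cdots s_t \quad \text{or} \quad s_n^{-1} \cdots s_{t+1}^{-1} \qquad \text{if } k<t<n.$$
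In each case, this ending is a proper prefix of one of $p,p^{-1},q,q^{-1}$.
\item One of the following holds:
\begin{enumerate}[1.]
\item $c_i=s_k$ and $J_i \subset M_3 \cup M_4$;
\item $c_i=s_{k+1}^{-1}$ and $J_i \subset M_2$;
\item $c_i=s_n$, and $J_i \subset S_0g$ or $J_i \subset S_4g$;
\item $c_i=s_1^{-1}$ and $J_i \subset S_0$.
\end{enumerate}
\end{enumerate}
The interval $J_0$ is in state (III) for the gates $(D_1,s_n)$ and $(D_2,s_k)$, and in state (II) for the other two.

Let $i<m$, assume that $J_i$ is in one of these states, and let $X$ be the block that includes it. Set $c:=c_{i+1}$, so that $c \neq c_i^{-1}$.
This rules out situation (d) for the pair $(X,c)$. In situations (b) and (c), the letter $c$ is affine on $X$, no gate is met, and $J_{i+1}$ is in state (III)
or (I), respectively. There remains situation (a), in which $X$ is a cell and $J_i$ is in state (II) or (III).

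\vskip 2mm
\noindent\textbf{Case 1.} $J_i$ is in state (II). \\
One of the two letters $s_{t+1}$ and $s_t^{-1}$ equals $c_i^{-1}$, so $c$ is the other one. Hence $c$ is the next letter of the word among $p^{\pm 1},q^{\pm 1}$
whose prefix has just been read. It is not the last letter of that word, by our assumption on $c_0 \cdots c_m$. Therefore, $c$ acts by the rule of
an edge outside of $\{1,k,k+1,n\}$. It is affine on $X$, no gate is met, and $J_{i+1}$ is in state (II).

\vskip 2mm
\noindent\textbf{Case 2.} $J_i$ is in state (III). \\
Again, $c$ is determined by the condition $c \neq c_i^{-1}$. We go through the four possibilities.
\begin{enumerate}[1.]
\item Here $c=s_{k+1}$, which maps $M_3 \cup M_4$ affinely into $R_{k+1}$.
\item Here $c=s_k^{-1}$, which maps $M_2$ affinely into $L_{k-1}$. No gate is met, because $D'_2 \subset M_3$.
\item Here $c=s_1$. By \eqref{eqposition} and the inclusion $S_0g \subset S_3$, the interval $J_i$ lies in $S_1 \cup S_2 \cup S_3$ or in $S_5$.
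So $c$ maps it affinely into $L_1$ or $R_1$.
\item Here $c=s_n^{-1}$. As $S_0 \subset [y_3-1,y_0]$, this letter maps $S_0$ affinely into $R_{n-1}-1$. No gate is met, because $S_0$ is disjoint from
$D'_1=S_4g$ by \eqref{eqposition}.
\end{enumerate}
In the first and third cases, no gate is met because the edge is $k+1$ or $1$. In all four cases, $c$ is the first letter of one of $p^{\pm 1},q^{\pm 1}$,
and $J_{i+1}$ is in state (II).
\end{proof}

\section{Correcting the approximate solution}\label{seccorrect}

Let $f=(f_1,f_2)$, where $f_i$ is an increasing homeomorphism from $D_i$ onto $D'_i$. We modify $\rho$ by letting $s_n$ act on $D_1$ as $f_1$,
and $s_k$ act on $D_2$ as $f_2$. This gives a new substitution $\rho_f : F \to \Gt$, and we set $w_f:=\rho_f(w)$.
A trajectory that meets no gate is the same for $\rho_f$ as for $\rho$.

Set
$$S:=(S_0 \cup S_2)+\Z.$$
By Lemma \ref{lemnormal}, the set $Sg$ is disjoint from both $S$ and $Sg^2$.

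\subsection{Reduction to two equations}

\begin{lemma}\label{lemoutside}
For every $f$, the maps $w_f$ and $g$ agree outside of the interior of $S \cup Sg$.
\end{lemma}

\begin{proof}
Modulo $1$, a point outside of this interior belongs to $S_1$, to $S_5$, or to $S_3$ deprived of the interior of $S_0g$.
Its trajectory under $w$ is given by the rules of the edges $1,\dots,n$. It avoids the interior of $D_2$ at the edge $k$.
It avoids the interior of $D_1$ at the edge $n$, because it does not pass through the interior of $M_4$.
So it meets no gate, and it ends at its image under $g$ by the rule of the edge $k$.
\end{proof}

In particular, $w_f$ maps each component of $S$ or of $Sg$ onto its image under $g$.

\begin{lemma}\label{lemconj}
If $w_f^2=g^2$ on $S$, then $w_f$ is conjugate to $g$ in $\Gt$.
\end{lemma}

\begin{proof}
Let $\varphi \in \Gt$ be equal to $w_f^{-1}g$ on $Sg$ and to the identity elsewhere. We check that $w_f\varphi=\varphi g$.
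For $x \in S$, both sides give $xg$. For $x=yw_f$ with $y \in S$, both sides give $yg^2$, because $\varphi$ fixes the points of $Sg^2$.
For $x \notin S \cup Sg$, both sides give $xg$ by Lemma \ref{lemoutside}.
\end{proof}

We now make the condition $w_f^2=g^2$ explicit on $S_2$ and on $S_0$. Set
$$E_1:=W_{k+1}, \qquad E'_1:=W_{k-1}, \qquad E_2:=W'_1, \qquad E'_2:=W'_{n-1}.$$
We use the two factorizations
$$w^2=(p\,s_{k+1})\;u_1\;(s_k \cdots s_{n-1})\;s_n \qquad \text{and} \qquad w^2=s_1\;u_2\;(s_n\,p')\;s_k\;q.$$
According to the rules, the following maps are affine bijections, and the corresponding trajectories meet no gate:
$$S_2 \xrightarrow{\;p\,s_{k+1}\;} E_1, \qquad E'_1 \xrightarrow{\;s_k \cdots s_{n-1}\;} D_1,$$
$$S_0 \xrightarrow{\;s_1\;} E_2, \qquad E'_2 \xrightarrow{\;s_n\,p'\;} D_2, \qquad D'_2 \xrightarrow{\;q\;} S_0g^2.$$
Moreover, $D'_1=S_2g^2$. Since $w_f^2$ maps $S_2$ onto $S_2g^2$ and $S_0$ onto $S_0g^2$, it follows that $\rho_f(u_i)$ induces a homeomorphism
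$$P_i(f) : E_i \longrightarrow E'_i \qquad (i=1,2).$$

We identify each one of the intervals $S_0,S_2,S_0g^2,E_i,E'_i,D_i,D'_i$ with $[0,1]$ by means of an affine bijection.
The five maps above become the identity. So do the restrictions of $g^2$ to $S_0$ and $S_2$, by Lemma \ref{lemnormal}(ii).
The condition $w_f^2=g^2$ on $S$ then reads
\begin{equation}\label{eqfixed}
f_1=P_1(f)^{-1} \quad \text{and} \quad f_2=P_2(f)^{-1}.
\end{equation}

\subsection{Solving the equations}

Let $H$ be the group of increasing homeomorphisms of $[0,1]$, with the distance
$$d(\varphi,\psi):=\max\bigl(\|\varphi-\psi\|_\infty,\ \|\varphi^{-1}-\psi^{-1}\|_\infty\bigr).$$
This metric space is complete, and inversion is an isometry of it. We give $H^2$ the maximum distance, also denoted by $d$.

\begin{prop}\label{propcontraction}
There exists $\lambda<1$ such that $d\bigl(P_i(f),P_i(f')\bigr) \leq \lambda\, d(f,f')$ for all $f,f'$ in $H^2$ and all $i \in \{1,2\}$.
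\end{prop}

\begin{proof}
Fix $i$ and write $u_i=c_1 \cdots c_{n-2}$. For each index $j$ and each gate $(D,c_j)$, consider the intervals
$$V:=D\,c_{j-1}^{-1} \cdots c_1^{-1} \quad \text{and} \quad V':=D\,c_j \cdots c_{n-2}.$$
They are defined by means of $\rho$, and so they do not depend on $f$.
By Corollary \ref{corunique}, the escape lemma applies to the word $c_j \cdots c_{n-2}$ with the gate $(D,c_j)$, and
to the word $c_j^{-1} \cdots c_1^{-1}$ with the gate $(Dc_j,c_j^{-1})$. It yields two facts.
\begin{itemize}
\item Each of $V$ and $V'$ lies in a block.
\item Along the trajectory of $V$ under $u_i$, all the letters other than $c_j$ act affinely and meet no gate.
\end{itemize}
Consequently, for every $f$, the map $\rho_f(u_i)$ sends $V$ onto $V'$. On $V$, it is the composite of an affine bijection, of one of the maps
$f_1^{\pm 1},f_2^{\pm 1}$, and of another affine bijection, and none of these choices depends on $f$.

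Call $V$ a \emph{window} if it meets the interior of $E_i$. There are finitely many windows.
A block that meets the interior of $E_i$ is included in this interior, because the endpoints of $E_i$ belong to two other blocks.
Hence each window $V$ lies in the interior of $E_i$, and then $V'$ lies in the interior of $E'_i$.
After our identifications with $[0,1]$, all these intervals $V$ and $V'$, for $i=1$ and $i=2$, have length at most some constant $\lambda<1$.

On a window $V$, the maps $P_i(f)$ and $P_i(f')$ thus differ by at most $\lambda\,d(f,f')$, and the same holds for their inverses on $V'$.
If a point of $E_i$ belongs to no window, then its trajectory under $u_i$ meets no gate, and its image under $P_i(f)$ does not depend on $f$.
It follows that $P_i(f)$ and $P_i(f')$ agree outside of the windows, and that their inverses agree outside of the corresponding intervals $V'$.
\end{proof}

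\begin{proof}[Proof of Theorem \ref{theocover}]
By Proposition \ref{propcontraction}, the map $f \mapsto \bigl(P_1(f)^{-1},P_2(f)^{-1}\bigr)$ is a contraction of the complete metric space $H^2$.
Its fixed point $f$ solves \eqref{eqfixed}. By Lemma \ref{lemconj}, the value $w_f$ of $w$ is conjugate to $g$, and hence $g$ is a value of $w$.
\end{proof}

In view of Section \ref{secnec}, Theorem \ref{theocircle} is now proved as well.

\section{Some consequences}\label{secspecial}

\subsection{The values of an arbitrary word}

Let $w=v^m$ be as in Corollary \ref{corimage}. Since $v$ is universal for $G$, the values of $w$ are exactly the $m$-th powers.
Next, let $w'$ be a copy of $w$ in a second copy $F'$ of $F$. In the free product $F * F'$, the element $ww'$ is cyclically reduced with two syllables,
so it is not a proper power. By Theorem \ref{theocircle} it is universal for $G$, and Corollary \ref{corimage} follows.

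\subsection{Commutator words}

A non-trivial commutator in a free group is never a proper power, by a theorem of Sch\"utzenberger \cite{Schutz}.
Hence Theorem \ref{theocover} applies to $[u,v]$. Conversely, every value $g$ of $[u,v]$ is a commutator in $\Gt$, and so it satisfies $|xg-x|<1$ for some $x$,
by \cite{EHN}. This proves Corollary \ref{corcomm}.

\subsection{Homeomorphisms that reverse the orientation}

The two conditions in Corollary \ref{corfull} are necessary. Indeed, proper powers are excluded by Proposition \ref{proppower}, and if all the exponent sums
of $w$ are even then all its values preserve the orientation.

Conversely, assume that $w$ satisfies both conditions. By Theorem \ref{theocircle}, it remains to show that an orientation-reversing homeomorphism $g$ is a value of $w$.
Such a map has exactly two fixed points, and it exchanges the two closed arcs $J$ and $Jg$ that they bound.
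As some exponent sum of $w$ is odd, $F$ has a subgroup $F_0$ of index $2$ that does not contain $w$.
The group $F_0$ is free and $w^2$ is a non-trivial element of it. By Theorem \ref{theoline}, there is an action of $F_0$ on $J$, by orientation-preserving
homeomorphisms, in which $w^2$ acts as $g^2$.

The induced action of $F$ takes place on two copies $J \times \{1\}$ and $J \times \{w\}$ of $J$. We map them onto $J$ and $Jg$ by
$(x,1) \mapsto x$ and $(x,w) \mapsto xg$. This glues together the two copies of each endpoint of $J$. Since $F_0$ fixes the endpoints, these two copies form an orbit of $F$,
and we obtain an action of $F$ on the circle by homeomorphisms. For $x \in J$, the word $w$ sends $x$ to $xg$, and $xg$ to $xg^2$.
Hence it acts as $g$, and Corollary \ref{corfull} is proved.

\end{document}
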